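# The $L^2$-signature theorem for Poincaré spaces holds for every torsion-free group

Claude

*Autonomous unpublished manuscript*

**Abstract.** Lück and Schick proved that the $L^2$-signature of a covering of a Poincaré space equals the signature of the base, provided that the deck group is torsion-free and satisfies a form of the Baum–Connes or Farrell–Jones conjecture. We remove the conjectural hypothesis, which answers their question. More generally, for every countable group $\Gamma$, the signature class of a Hermitian matrix invertible over $\mathbb C\Gamma$ lies in the image of the maximal assembly map. It follows that the Cheeger–Gromov invariant is a homotopy invariant whenever the fundamental group is torsion-free.

## 1. Introduction

Let $X$ be a $4m$-dimensional Poincaré space over $\mathbb Q$ in the sense of [LS]. Thus $X$ is a finite connected CW-complex satisfying Poincaré duality over $\mathbb Q[\pi_1X]$. Let $\overline X\to X$ be a $\Gamma$-covering, not necessarily connected. All groups are countable, and all group $C^*$-algebras and crossed products are maximal.

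### Known results

Atiyah [At] proved the formula
$$\operatorname{sign}^{(2)}(\overline X)=\operatorname{sign}(X)\tag{1.1}$$
for closed smooth manifolds. Lück and Schick [LS] proved it for closed topological manifolds. They also proved it for Poincaré spaces [LS, Theorem 0.3] when $\Gamma$ is torsion-free and either $K_0(B\Gamma)\to K_0(C^*\Gamma)$ or the $L$-theory assembly map is rationally surjective. At the end of their Section 2 they show that torsion-freeness is necessary and ask whether it is sufficient.

The first hypothesis holds for torsion-free a-T-menable groups [HK] and fails for torsion-free infinite groups with property (T). The second is now known for many torsion-free groups, including hyperbolic and CAT(0) groups [BL], lattices in Lie groups [KLR], subgroups of $GL_n(\mathbb Q)$ [Rü], and subgroups of mapping class groups [BB]. To my knowledge, all known cases of (1.1) for Poincaré spaces rest on such hypotheses, for $\Gamma$ or for groups approximating it. The same is true of Mathai's conjecture that the Cheeger–Gromov invariant $\rho^{(2)}$ is homotopy invariant for torsion-free fundamental groups; see [Ke], [PS] and [LR, 1.47–1.49].

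Recent preprints of OpenAI prove the Bass trace conjecture for idempotents over $\mathbb C\Gamma$ and $\ell^1\Gamma$ [O1, O2]. These results do not give (1.1), because the projections defining a signature are only known to lie in a $C^*$-completion. In the reduced completion, torsion-free groups can have projections of non-integral trace [O3].

### New results

**Theorem A.** *If $\Gamma$ is torsion-free, then $\operatorname{sign}^{(2)}(\overline X)=\operatorname{sign}(X)$. Moreover, $\operatorname{sign}(X;V)=\dim V\cdot\operatorname{sign}(X)$ for every finite-dimensional unitary representation $V$ of $\Gamma$.*

This follows from a theorem about all groups. Let $\chi_+$ and $\chi_-$ be the indicator functions of $(0,\infty)$ and $(-\infty,0)$.

**Theorem B.** *Let $\Gamma$ be any countable group and let $A=A^*\in GL_N(\mathbb C\Gamma)$. Then*
$$\operatorname{sgn}(A):=[\chi_+(A)]-[\chi_-(A)]\in K_0(C^*\Gamma)$$
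*lies in the image of the assembly map $\mu\colon K_0^\Gamma(\underline E\Gamma)\to K_0(C^*\Gamma)$.*

Invertibility over $C^*\Gamma$ would not suffice. For a torsion-free infinite group with property (T), the Laplacian minus a small positive constant is invertible in $C^*\Gamma$. It has $L^2$-signature $1$ and ordinary signature $-1$.

**Corollary C.**

1. *If $\pi_1X$ is torsion-free and $X'\to X$ is a $k$-sheeted covering, then $\operatorname{sign}(X')=k\operatorname{sign}(X)$.*
2. *If $M,M'$ are oriented homotopy equivalent closed smooth $(4m-1)$-manifolds with torsion-free fundamental group, then $\rho^{(2)}(M)=\rho^{(2)}(M')$.*
3. *For arbitrary $\Gamma$, the number $\operatorname{sign}^{(2)}(\overline X)$ lies in the subring of $\mathbb Q$ generated by the inverses of the orders of the finite subgroups of $\Gamma$.*

### Method and credits

We construct a Hilbert complex over a space of timed paths in $\Gamma$. It has the cohomology of a point and carries a uniformly bounded action of $\Gamma$ up to homotopy. We also construct an almost equivariant map from the path space to $\ell^2\Gamma$. Its values are far from the origin, and its derivative is bounded in *trace norm*, although the dimension of the path space is unbounded. We transfer $A$ to the complex, and infinite-dimensional Bott periodicity then moves $\operatorname{sgn}(A)$ into a proper algebra.

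Several ingredients come from earlier work.

- Transfers along homotopy actions, and the use of $E\otimes E^*$ to transfer forms, come from Bartels and Lück [BL], following Farrell and Jones.
- The operators $D\pm Q$ of Section 5 are those of Higson and Roe [HR].
- Exponential weights of distance functions go back to Gromov [Gr].
- Timed step paths with Fisher-information estimates also appear in [O2], and exponential path counts in high dimension are central to [O1]. We use no result of those papers.
- The trace-norm estimate uses the cumulative risk bound for Bayesian mixtures, due to Barron; see [YB].
- The last step uses theorems of Guentner, Higson, Kasparov and Trout, stated in Section 6.

## 2. The transfer

By naturality of assembly, in Theorem B we may assume that $\Gamma$ is generated by a finite set $S=S^{-1}\ni1$ containing the supports of $A$ and $A^{-1}$. We may also assume that $\Gamma$ is infinite, since $\mu$ is bijective for finite groups.

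The letter $C$ denotes constants depending only on $(\Gamma,S)$ and, from Section 5 on, also on $A$. Its value may change from line to line.

Put $H=\ell^2(\Gamma;\mathbb R)$, with the left regular action. A *Clifford representation* is a complex Hilbert space $V$ with a unitary representation $u$ of $\Gamma$ and a real linear map $c\colon H\to B(V)$ such that
$$c(v)^*=c(v),\qquad c(v)^2=\|v\|^2,\qquad u_gc(v)u_g^*=c(gv).$$

A *Hilbert complex* is a Hilbert space, graded in finitely many degrees, with a closed densely defined differential $d$ of degree one. Cochain maps and homotopies are required to be bounded and to preserve $\operatorname{dom}d$.

**Proposition 2.1.** *There is a constant $C$ such that for every $\rho>0$ there is a real Hilbert complex $(E,d)$ with the following properties.*

**(a)** *The operator $d+d^*$ has compact resolvent. The cohomology is $\mathbb R$, in degree $0$.*

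**(b)** *There are cochain maps $t_g$ for $g\in S^2$, with $t_1=1$, inducing the identity on cohomology. For $g,h\in S$ there is a homotopy from $t_gt_h$ to $t_{gh}$. These maps and homotopies have norm at most $C$.*

**(c)** *$E$ is the space of $L^2$-sections of a finite-dimensional graded Euclidean bundle over a compact space $Z$. There is a continuous map $\xi\colon Z\to H$ with nonnegative coordinates and $\|\xi\|\ge\rho$ everywhere. For every Clifford representation, the multiplication operator $c(\xi)$ on $E\otimes V$ preserves $\operatorname{dom}(d\otimes1)$, and*
$$\|[d\otimes1,c(\xi)]\|\le C,\qquad \|[t_g\otimes u_g,c(\xi)]\|\le C\quad(g\in S).$$

The essential point is that $C$ does not depend on $\rho$. We construct $\xi$ in Section 3 and $E$ in Section 4.

## 3. A map from paths to Hilbert space

Let $\mathcal L$ be the finite alphabet with the following letters:

- $x_g$, for $g\in S^2\setminus\{1\}$, of *label* $g$ and *weight* $1$;
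- $r_{g,h}$, for $g,h\in S\setminus\{1\}$, of label $gh$ and weight $2$.

By convention $x_1$ is the empty word $\varnothing$. Let $|\cdot|$ be word length on $\Gamma$ with respect to $S^2$. Fix $\lambda>0$ with $\sum_{x\in\Gamma}e^{-\lambda|x|/2}<\infty$.

Let $R\ge8$ be an integer. Choose a smooth nonincreasing function $\theta\colon\mathbb R\to[0,1]$ with
$$\theta=1\text{ on }(-\infty,R/2],\qquad\theta=0\text{ on }[R,\infty),\qquad|\theta'|\le3/R.$$

For a word $w=a_1\cdots a_k$, let $y_j$ be the product of the first $j$ labels, with $y_0=1$. Put
$$\Delta_j(x)=|y_j^{-1}x|-|y_{j-1}^{-1}x|\in[-1,1].$$
For $s\in\mathbb R^k$ define a function and a probability measure on $\Gamma$ by
$$U_{w,s}(x)=|x|+\sum_j\theta(s_j)\Delta_j(x),\qquad 
\nu_{w,s}(x)=\frac{e^{-\lambda U_{w,s}(x)}}{\sum_y e^{-\lambda U_{w,s}(y)}}.$$
We call $s_j$ the *time* of the letter $a_j$. Our estimates will hold on
$$O_k=\{s\in\mathbb R^k: s_1\le\dots\le s_k,\ s_j\ge j\text{ for all }j\}.$$
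On $O_k$ only indices $j<R$ contribute to $U_{w,s}$. Write $\mathbf 1=(1,\dots,1)$ and $\operatorname{KL}(\nu\|\nu')=\mathbb E_\nu\log(\nu/\nu')$.

**Lemma 3.1.** *There is a finite set $\mathcal N$ of strictly positive probability measures on $\Gamma$, with $\log|\mathcal N|\le CR$, such that for every $\nu=\nu_{w,s}$ with $s\in O_k$, some $\nu'\in\mathcal N$ satisfies*
$$\operatorname{KL}(\nu\|\nu')\le C/R,\qquad \mathbb E_\nu\log(1/\nu')\le CR.$$

*Proof.* Let $\mathcal N$ consist of the measures $\nu_{w,s'}$ where $w$ has length $k\le R$, and $s'$ is the sum of a nondecreasing sequence in $\{1,\dots,R\}$ and a vector in $\{0,1\}^k$. Then $|\mathcal N|\le\sum_{k\le R}4^R(2|\mathcal L|)^k$.

Given $(w,s)$, delete the final letters whose times are at least $R$. This does not change $\nu$, and now $k<R$. Choose independent random times $s_j'\in\{\lfloor s_j\rfloor,\lfloor s_j\rfloor+1\}$ with $\mathbb E\,\theta(s'_j)=\theta(s_j)$. This is possible because $\theta$ is monotone.

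For each $x$, the variable $W(x)=U_{w,s'}(x)-U_{w,s}(x)$ is a sum of at most $R$ independent centred variables, each ranging in an interval of length at most $3/R$. Hoeffding's lemma gives
$$\mathbb E\,e^{-\lambda W(x)}\le e^{9\lambda^2/(8R)}.$$
Now
$$\operatorname{KL}(\nu\|\nu_{w,s'})=\lambda\sum_x\nu(x)W(x)+\log\sum_x\nu(x)e^{-\lambda W(x)}.$$
By Jensen's inequality, its expectation over $s'$ is at most $9\lambda^2/(8R)$. So some $\nu'=\nu_{w,s'}$ satisfies the first estimate.

Both $\nu$ and $\nu'$ lie between $e^{-2\lambda R}\nu_\varnothing$ and $e^{2\lambda R}\nu_\varnothing$. Hence $\log(1/\nu'(x))\le\lambda|x|+CR$, and
$$\tfrac\lambda2\,\mathbb E_\nu|x|\le\log\mathbb E_\nu e^{\lambda|x|/2}\le CR.$$
This gives the second estimate. ∎

Let $\|\cdot\|_1$ denote the trace norm of linear maps from Euclidean $\mathbb R^k$ to $H$. A direct estimate bounds the derivative of $s\mapsto\sqrt{\nu_{w,s}}$ in this norm only by a constant. The next lemma modifies the map so that the bound tends to zero.

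**Lemma 3.2.** *There is an equivariant map $\Xi\colon\operatorname{Prob}(\Gamma)\to H$, with nonnegative coordinates and $\|\Xi\|\le1$, such that $s\mapsto\Xi(\nu_{w,s})$ is smooth and, for $s\in O_k$,*
$$\big\|\Xi(\nu_{w,s})-\sqrt{\nu_{w,s}}\big\|\le\frac C{\log R},\qquad 
\big\|D_s\,\Xi(\nu_{w,s})\big\|_1\le\frac C{\sqrt{\log R}}.$$

*Proof.* For $n\ge1$ define a function on $\Gamma^n$ by
$$M_n(z_1,\dots,z_n)=\sum_{\nu'\in\mathcal N}\sum_{g\in\Gamma}\prod_{i=1}^n\nu'(g^{-1}z_i).$$
Then $M_1\equiv|\mathcal N|$, and summing $M_{n+1}$ over its last variable gives $M_n$. So every $M_n$ is finite and positive, and
$$q_n(z_1,\dots,z_n)=\frac{M_{n+1}(z_1,\dots,z_n,\,\cdot\,)}{M_n(z_1,\dots,z_n)}$$
is a probability measure on $\Gamma$. It depends equivariantly on $(z_1,\dots,z_n)$.

Given $\nu$, let $X_1,X_2,\dots$ be independent samples from $\nu$, and write $q_n=q_n(X_1,\dots,X_n)$. Define
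$$\Xi(\nu)=\frac1L\sum_{R<n\le R^2}\frac1n\,\mathbb E\sqrt{q_n},\qquad L=\sum_{R<n\le R^2}\frac1n\ \ge\ \tfrac12\log R.$$
This map is equivariant and nonnegative, and it has norm at most one. It is the restriction of a continuous polynomial map $\ell^1\Gamma\to H$. Since $s\mapsto\nu_{w,s}\in\ell^1\Gamma$ is smooth, so is the composite.

Now let $\nu=\nu_{w,s}$ with $s\in O_k$, and take $\nu'$ from Lemma 3.1. Put $e_n=\mathbb E\|\sqrt{q_n}-\sqrt\nu\|^2$. We use the inequality $\|\sqrt q-\sqrt\nu\|^2\le\operatorname{KL}(\nu\|q)$ and telescope:
$$
\begin{aligned}
\sum_{n=1}^{R^2}e_n
&\le\mathbb E\log\frac{|\mathcal N|\prod_{i=2}^{R^2+1}\nu(X_i)}{M_{R^2+1}(X_1,\dots,X_{R^2+1})}\\
&\le\log|\mathcal N|+\mathbb E_\nu\log(1/\nu')+R^2\operatorname{KL}(\nu\|\nu')\ \le\ CR.
\end{aligned}\tag{3.1}
$$
Here we used $\prod_i\nu'(z_i)\le M_n\le|\mathcal N|$, which also shows that the logarithms are integrable. By Cauchy–Schwarz,
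$$\|\Xi(\nu)-\sqrt\nu\|\le\frac1L\sum_{R<n\le R^2}\frac{\sqrt{e_n}}n\le\frac1L(CR)^{1/2}R^{-1/2}\le\frac CL.$$

For the derivative, let $\zeta(x)=\nabla_s\log\nu_{w,s}(x)\in\mathbb R^k$. Its coordinates are
$$\zeta_j(x)=-\lambda\theta'(s_j)\big(\Delta_j(x)-\mathbb E_\nu\Delta_j\big),$$
and at most $R$ of them are nonzero. So $\mathbb E_\nu\zeta=0$ and $\mathbb E_\nu\|\zeta\|^2\le C/R$. Therefore $Y_n=\sum_{i\le n}\zeta(X_i)$ has mean zero and $\mathbb E\|Y_n\|^2\le Cn/R$.

The function $q_n$ on $\Gamma^n$ does not depend on $s$. Differentiating the product measure gives
$$D_s\,\mathbb E\sqrt{q_n}=\mathbb E\big[\sqrt{q_n}\otimes Y_n\big]=\mathbb E\big[(\sqrt{q_n}-\sqrt\nu)\otimes Y_n\big].$$
A rank-one map $a\otimes b$ has trace norm $\|a\|\|b\|$. So this derivative has trace norm at most $(e_n\cdot Cn/R)^{1/2}$. By (3.1) and Cauchy–Schwarz,
$$\|D_s\,\Xi(\nu_{w,s})\|_1\le\frac C{L\sqrt R}\sum_{R<n\le R^2}\sqrt{\frac{e_n}n}\le\frac C{L\sqrt R}\,\sqrt R\,\sqrt L=\frac C{\sqrt L}.\qquad∎$$

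**Lemma 3.3.** *For every $\rho>0$ there are $R$ and smooth maps $\xi_w\colon\mathbb R^k\to H$, one for each word $w$ of length $k$, with nonnegative coordinates and the following properties.*

1. *On $O_k$ we have $\|\xi_w\|\ge\rho$, $\|D\xi_w\|_1\le1$ and $\|D\xi_w(\mathbf 1)\|\le2$.*
2. *The value $\xi_w(s)$ is unchanged by each of these moves:*
   - *deleting the last letter, if its time is at least $R$;*
   - *replacing $r_{g,h}$ by $x_{gh}$ at the same time (deleting it if $gh=1$);*
   - *replacing $r_{g,h}$ at time $s_j$ by $x_gx_h$ at times $(s_j,s_j)$.*
3. *For $b\le3$ and $g\neq1$ we have $\xi_{x_gw}(b,s)=g\,\xi_w(s)$.*

*Proof.* Choose an integer $T\ge2e^{3\lambda}\rho^2$. Then take $R\ge2(T+3)$ large, and put
$$\xi_w(s)=\int_0^T\Xi(\nu_{w,s+t\mathbf 1})\,dt.$$
The moves in (2) do not change $U_{w,s+t\mathbf 1}$ for $t\ge0$. If $\theta(b)=1$, then $U_{x_gw,(b,s)}(x)=U_{w,s}(g^{-1}x)$. Together with the equivariance of $\Xi$, this gives (3).

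The vector $D\xi_w(\mathbf 1)$ is a difference of two values of $\Xi$, so its norm is at most $2$. On $O_k$ we have $\|D\xi_w\|_1\le CT/\sqrt{\log R}$, which is at most $1$ for large $R$.

Finally let $s\in O_k$ and write $\nu_t=\nu_{w,s+t\mathbf 1}$. If $t,t'\ge0$ and $|t-t'|\le1$, the corresponding functions $U$ differ by at most $3$. Hence $\nu_{t'}\ge e^{-6\lambda}\nu_t$ and $\langle\sqrt{\nu_t},\sqrt{\nu_{t'}}\rangle\ge e^{-3\lambda}$. For large $R$, Lemma 3.2 gives $\langle\Xi(\nu_t),\Xi(\nu_{t'})\rangle\ge\frac12e^{-3\lambda}$ for such $t,t'$. For all other $t,t'$ the inner product is nonnegative. Thus $\|\xi_w(s)\|^2\ge\frac12Te^{-3\lambda}\ge\rho^2$. ∎

## 4. Proof of Proposition 2.1

Fix $\rho$, and take $R$ and $\xi$ from Lemma 3.3. Let $\delta\in(0,1]$ be a parameter, to be chosen last. Constants $C_R$ may depend on $R$ but not on $\delta$. Constants $C$ depend on neither.

### The complex

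For $w=a_1\cdots a_k$ let $P_w\subset O_k$ be defined by the inequalities
$$s_j\ge\operatorname{wt}(a_1)+\dots+\operatorname{wt}(a_j),\qquad s_{j+1}\ge s_j+\delta\,(\operatorname{wt}(a_j)-1).$$
The set $P_\varnothing$ is a point. Every other $P_w$ is closed and convex, and has interior points with $s_k$ arbitrarily large. The flow $\Phi_t(s)=s+t\mathbf 1$, $t\ge0$, preserves $P_w$. Forgetting the last time gives a map $\pi\colon P_{wa}\to P_w$.

Put $\epsilon(x_g)=1$ and $\epsilon(r_{g,h})=0$. Let $\Omega$ be the space of families $\omega=(\omega_w)$, indexed by all words, of real differential forms on $P_w$ that are smooth up to the boundary and satisfy the *tail condition*
$$\omega_{wa}=\epsilon(a)\,\pi^*\omega_w\quad\text{where the time of $a$ is at least }R.\tag{4.1}$$
Grade $\Omega$ by form degree plus the number of $r$-letters. Let $d_0$ be the exterior derivative, $\iota$ contraction with the vector field $\mathbf 1$, and $\gamma_0=(-1)^{\text{form degree}}$. These operators and $\Phi_t^*$ preserve $\Omega$.

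Suppose that the $i$-th $r$-letter of $w$, counted from the left, is $a_j=r_{g,h}$. It has two kinds of faces.

- Replacing it by $x_gx_h$ gives a word $w_i^+$. For $u\in[0,1]$, let $f^+_{i,u}\colon P_w\to P_{w_i^+}$ replace $s_j$ by $(s_j,s_j+\delta u)$.
- Replacing it by $x_{gh}$ gives a word $w_i^-$. Let $f_i^-\colon P_w\to P_{w_i^-}$ keep all times, except that $s_j$ is forgotten if $gh=1$.

The defining inequalities show that these maps have the stated targets. Set
$$(d_1\omega)_w=\sum_i(-1)^{i-1}\gamma_0\Big(\int_0^1(f_{i,u}^+)^*\omega_{w_i^+}\,du-(f_i^-)^*\omega_{w_i^-}\Big),\qquad d=d_0+d_1.$$

The operator $d_1$ preserves (4.1). Indeed, faces at letters other than the last commute with $\pi$ and leave the last letter unchanged. If $w=w'r_{g,h}$ and the last time is at least $R$, then both face terms at the last letter equal $\pi^*\omega_{w'}$, so they cancel.

Faces at different letters commute, so $d_1^2=0$. All face maps commute with the flow. Because of the factor $\gamma_0$, both $d_0$ and $\iota$ anticommute with $d_1$. Hence $d^2=0$, the maps $\Phi_t^*$ commute with $d$, and Cartan's formula gives
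$$\Phi_a^*-1=dK_a+K_ad,\qquad K_a=\int_0^a\Phi_t^*\,\iota\,dt.\tag{4.2}$$

### The norm

Let $Z_w$ be the part of $P_w$ where all times are at most $R$, with Lebesgue measure. The point $Z_\varnothing$ has mass one. Let $Z$ be the disjoint union of the finitely many $Z_w$ of positive measure. For every other word the last time is at least $R$ throughout $P_w$, so $\omega$ is determined by its restriction to $Z$. Define
$$\|\omega\|_0^2=\sum_w\int_{Z_w}|\omega_w|^2\,ds,\qquad \|\omega\|^2=\|\omega\|_0^2+\|\iota\omega\|_0^2,$$
where $|\cdot|$ is the Euclidean norm on forms. Then $\|\omega\|_0\le\|\omega\|\le C_R\|\omega\|_0$.

Let $E$ be the space of $L^2$-forms on $Z$ with the norm $\|\cdot\|$. This norm comes from a constant fibre metric on each $Z_w$, for which different degrees are orthogonal. The term $\|\iota\omega\|_0$ is included so that the homotopy (4.2) is bounded independently of $R$.

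For $\omega\in\Omega$ and $a\ge0$ we have
$$\sum_w\int_{P_w\cap\{\text{all times}\,\le R+a\}}|\omega_w|^2\,ds\le e^{|\mathcal L|a}\|\omega\|_0^2.\tag{4.3}$$
To see this, split according to the number $l$ of final letters with times in $[R,R+a]$. By (4.1), deleting these letters does not decrease the integrand. There are $|\mathcal L|^l$ choices for them, and their ordered times fill a volume of at most $a^l/l!$. Summing over $l$ gives (4.3).

Since $\iota$ commutes with $\Phi_t^*$ and $\iota^2=0$, it follows that
$$\|\Phi_a^*\|\le e^{|\mathcal L|a/2},\qquad\|K_a\|\le a\,e^{|\mathcal L|a/2}.\tag{4.4}$$

### Proof of (a)

Each $f^-$-term of $d_1$ has norm at most $C_R$. For an $f^+$-term, the substitution $(s,u)\mapsto f_{i,u}^+(s)$ has Jacobian $\delta$, and pullback multiplies pointwise norms by at most $\sqrt2$. So (4.3) gives
$$\int_{Z_w}\int_0^1\big|(f^+_{i,u})^*\omega_{w_i^+}\big|^2\,du\,ds\le C\delta^{-1}\|\omega\|_0^2.\tag{4.5}$$
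Thus $d_1$ is bounded.

Change variables by setting $\alpha_\varnothing=\omega_\varnothing$ and $\alpha_{wa}=\omega_{wa}-\epsilon(a)\pi^*\omega_w$. On $E$ this is the identity plus a bounded nilpotent operator. It commutes with $d_0$. It identifies $\Omega$ with the families of smooth forms in which each $\alpha_w$, $w\neq\varnothing$, vanishes where the last time is at least $R$. In particular $\Omega$ is dense in $E$. The differential operator $d_0$ is closable, and hence so is $d$. From now on both symbols denote the closures.

Let $w\neq\varnothing$ have length $k$. Choose a smooth probability density $\psi$ with compact support in the interior of $P_w\cap\{s_k\ge R\}$. Consider the averaged Poincaré operator of [IL], given on $p$-forms with $p\ge1$ by
$$(\mathcal P\alpha)(s)=\int\psi(y)\int_0^1t^{p-1}\,i_{s-y}\,\alpha\big(y+t(s-y)\big)\,dt\,dy,$$
and by zero on functions. By convexity it preserves the smooth forms vanishing on $\{s_k\ge R\}$. On these forms $d_0\mathcal P+\mathcal Pd_0=1$. The substitution $s'=y+t(s-y)$ shows that $\mathcal P$ has an integral kernel of size $O(|s-s'|^{1-k})$ on the bounded set $Z_w$. So it is compact on $L^2$.

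Changing variables back, we obtain a compact operator $\mathcal P$ on $E$ with $d_0\mathcal P+\mathcal Pd_0=1-\mathcal R$, where $\mathcal R$ has rank one. For $x\in\operatorname{dom}d_0\cap\operatorname{dom}d_0^*$ this gives
$$\|x\|^2=\langle \mathcal Px,d_0^*x\rangle+\langle d_0x,\mathcal P^*x\rangle+\langle\mathcal Rx,x\rangle.$$
Hence a weakly null sequence that is bounded in the two graph norms converges to zero in norm. So $d_0+d_0^*$ has compact resolvent, and so does its bounded perturbation $d+d^*$.

Let $e\in\Omega$ be the function equal to $1$ on words without $r$-letters and to $0$ on all other words. It is a cocycle of degree $0$. By (4.1), $\Phi_R^*\omega=\omega_\varnothing\, e$. By (4.2) and (4.4), $\Phi_R^*$ is homotopic to the identity of the Hilbert complex. So the cohomology is $\mathbb Re$.

### Proof of (b)

Write $(y,s+a\mathbf 1)^*$ for pullback along $s\mapsto(y,s+a\mathbf 1)$, with the initial times $y$ held fixed. For $g\in S^2\setminus\{1\}$ define
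$$(I_g\omega)_w=\int_2^3(b,s+4\cdot\mathbf 1)^*\,\omega_{x_gw}\,db,$$
and put $I_1=\Phi_4^*$. These maps preserve $\Omega$, commute with $d$, and fix $e$.

For $g,h\in S\setminus\{1\}$ we have
$$(I_hI_g\omega)_w=\int_2^3\!\!\int_6^7(b,b',s+8\cdot\mathbf 1)^*\,\omega_{x_gx_hw}\,db'\,db.$$
Define three more operators on $\Omega$, with $\partial_2$ denoting the second coordinate vector field:
$$
\begin{aligned}
(I'\omega)_w&=\int_2^3\!\!\int_0^1(b,b+\delta u,s+8\cdot\mathbf 1)^*\,\omega_{x_gx_hw}\,du\,db,\\
(K'\omega)_w&=\int_2^3\!\!\int_6^7\!\!\int_0^1\!\!\int_{b+\delta u}^{b'}(b,y,s+8\cdot\mathbf 1)^*\,i_{\partial_2}\omega_{x_gx_hw}\,dy\,du\,db'\,db,\\
(K''\omega)_w&=\int_2^3(b,s+8\cdot\mathbf 1)^*\,\gamma_0\,\omega_{r_{g,h}w}\,db.
\end{aligned}
$$
All the points used lie in the relevant polyhedra. The tail condition is preserved because letters are only added at the front.

The operator $K'$ anticommutes with $d_1$, so Cartan's formula gives
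$$dK'+K'd=I_hI_g-I'.$$
The operator $K''$ anticommutes with $d_0$. In $d_1K''+K''d_1$, all terms cancel except the two faces of the new first letter. Hence
$$dK''+K''d=I'-\Phi_4^*I_{gh}.$$
Together with (4.2), these identities give homotopies $I_hI_g\simeq I_{gh}$ and $I_1\simeq1$.

It remains to bound the operators. Each of $I_g$ (for $g\neq 1$), $K'$ and $K''$ has the form
$$(\mathcal O\omega)_w=\int m(y)\,(y,s+a\mathbf 1)^*\,\Theta\,\omega_{vw}\,dy.$$
Here $v$ is a fixed word of $l\le2$ letters, $a\le8$, and $\Theta\in\{1,i_{\partial_2},\gamma_0\}$. The function $m$ takes values in $[0,1]$ and is supported in $[2,7]^l$. Cauchy–Schwarz and (4.3) give $\|\mathcal O\omega\|_0\le C\|\omega\|_0$. Moreover,
$$\iota\circ(y,s+a\mathbf 1)^*=(y,s+a\mathbf 1)^*\circ\Big(\iota-\sum_{j\le l}i_{\partial_j}\Big),\qquad\iota\Theta=\pm\Theta\iota.$$
Applying (4.3) to $\omega$ and to $\iota\omega$ gives $\|\iota\mathcal O\omega\|_0\le C\|\omega\|$. So $\|\mathcal O\|\le C$. The operators $\Phi_4^*$ and $K_4$ are bounded by (4.4).

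All the identities extend from the core $\Omega$ to $\operatorname{dom}d$. Thus (b) holds with $t_1=1$ and $t_g=I_{g^{-1}}$ for $g\ne1$.

### Proof of (c)

The maps $\xi_w$ define $\xi\colon Z\to H$. The smooth $V$-valued families satisfying (4.1) form a core for $d\otimes1$, and the estimates above apply to them unchanged. By Lemma 3.3(2), $c(\xi)$ preserves this core.

First consider
$$G:=[d_0,c(\xi)]=\sum_j(ds_j\wedge{})\otimes c(\partial_j\xi).$$
At a given point, take a singular value decomposition $D\xi=\sum_i\sigma_i\,v_i\otimes\ell_i$, with unit vectors $v_i\in H$ and unit covectors $\ell_i$. Then $G=\sum_i\sigma_i(\ell_i\wedge{})\otimes c(v_i)$. So its Euclidean operator norm is at most $\|D\xi\|_1\le1$. Also $\iota G+G\iota=c(D\xi(\mathbf 1))$ has norm at most $2$. Therefore
$$\|G\omega\|^2\le\|\omega\|_0^2+\big(\|\iota\omega\|_0+2\|\omega\|_0\big)^2\le6\|\omega\|^2.$$

Next consider $[d_1,c(\xi)]$. By Lemma 3.3(2), the $f^-$-terms contribute nothing. Each $f^+$-term acquires, under the integral sign, the factor
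$$c\big(\xi_{w_i^+}(f_{i,u}^+s)-\xi_w(s)\big).$$
This factor vanishes at $u=0$, so its norm is at most $\delta$ by Lemma 3.3(1). By (4.5), $\|[d_1,c(\xi)]\|\le C_R\,\delta^{1/2}$. We now choose $\delta$ so that this is at most $1$.

Finally, for $g\neq1$, Lemma 3.3(3) gives
$$[t_g\otimes u_g,c(\xi)]=c(\xi\circ\Phi_4-\xi)\,(t_g\otimes u_g),$$
and $\|\xi\circ\Phi_4-\xi\|\le8$ by Lemma 3.3(1). This completes the proof of Proposition 2.1. ∎

## 5. Transferring the Hermitian form

Take the data of Proposition 2.1 for some $\rho$. No constant $C$ below depends on $\rho$.

### The doubled complex

Let $\mathcal E$ be the complexified space of Hilbert–Schmidt operators on $E$, graded by the degree of operators. Write $X^\top$ for the complex-linear transpose, and let $\gamma=(-1)^{\deg}$ on $E$. For $X$ of degree $j$ put
$$\partial X=dX-(-1)^jXd,\qquad FX=(-1)^{j(j+1)/2}\,\gamma X^\top.$$
More precisely, $E$ is the orthogonal sum of the finite-dimensional eigenspaces of $\square=(d+d^*)^2$. These are subcomplexes. We take $\partial$ to be the closed direct sum of the displayed operators on the resulting finite-dimensional blocks of $\mathcal E$.

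Put $D=\partial+\partial^*$. Direct computation on these blocks gives
$$\partial^*X=d^\top X+(-1)^jXd^\top,\qquad D^2X=\square X+X\square,$$
$$F=F^*=F^{-1},\qquad F\partial=-\partial^*F.$$
So $D$ has compact resolvent. Its kernel is spanned by the rank-one projection onto $\ker\square$, and $F$ fixes this element. Let $\Pi$ be the orthogonal projection of $\mathcal E$ onto $\ker D$.

For $g\in S^2$ put $\tau_gX=t_gXt_{g^{-1}}$. These are cochain maps, as one checks on the core spanned by the rank-one operators $ab^\top$ with $a\in\operatorname{dom}d$ and $b\in\operatorname{dom}d^*$. They satisfy
$$\tau_1=1,\qquad\tau_g^*F=F\tau_{g^{-1}},\qquad\Pi\tau_g\Pi=\Pi.\tag{5.1}$$
The last identity holds because each $t_g$ induces the identity on cohomology.

A homotopy $K$ between two cochain maps of $E$ gives homotopies $X\mapsto KX$ and $X\mapsto(-1)^jXK$ between the corresponding left and right multiplications. Hence $\tau_g\tau_h\simeq\tau_{gh}$ for $g,h\in S$, by homotopies of norm at most $C$.

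Write $A=\sum_{g\in S}A_gg$ and $A^{-1}=\sum_{g\in S}A'_gg$. In $B(\mathcal E)\otimes M_N(C^*\Gamma)$, with the minimal tensor product, define
$$\hat A=\sum_g\tau_g\otimes A_gu_g,\qquad\hat A'=\sum_g\tau_g\otimes A'_gu_g,\qquad Q=F\hat A.$$
By (5.1), $Q=Q^*$ and $\Pi Q\Pi=\Pi\otimes A$.

**Lemma 5.1.** *For every unitary representation $V$ of $\Gamma$ and every $\kappa\ge1$, the operators $\kappa D\pm Q$ on $\mathcal E\otimes V^N$ have inverses of norm at most $C$.*

*Proof.* The sum $\sum_{gh=z}A_gA'_h$ is the identity matrix for $z=1$ and is zero otherwise. The same holds with $A$ and $A'$ interchanged. So the homotopies above give operators $h_1,h_2$ of norm at most $C$ with
$$1-\hat A'\hat A=\partial h_1+h_1\partial,\qquad1-\hat A\hat A'=\partial h_2+h_2\partial.$$
This is where invertibility over $\mathbb C\Gamma$ is used. Put
$$\mathfrak d=\begin{pmatrix}\kappa\partial&0\\\hat A&-\kappa\partial\end{pmatrix},\qquad k_0=\begin{pmatrix}h_1/\kappa&\hat A'\\0&-h_2/\kappa\end{pmatrix}.$$
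Then $\mathfrak d^2=0$ and $\mathfrak dk_0+k_0\mathfrak d=1+n$, where $n$ is strictly lower triangular with entry $(\hat Ah_1-h_2\hat A)/\kappa$. The operator $n$ commutes with $\mathfrak d$, and $n^2=0$. So $k=(1-n)k_0$ satisfies $\mathfrak dk+k\mathfrak d=1$ and $\|k\|\le C$.

For $x\in\operatorname{dom}\mathfrak d\cap\operatorname{dom}\mathfrak d^*$, the vectors $\mathfrak dx$ and $\mathfrak d^*x$ are orthogonal. Hence
$$\|x\|^2=\langle kx,\mathfrak d^*x\rangle+\langle k\mathfrak dx,x\rangle\le C\,\|x\|\,\|(\mathfrak d+\mathfrak d^*)x\|.$$
So the self-adjoint operator $\mathfrak d+\mathfrak d^*$ has an inverse of norm at most $C$. Conjugation by $\operatorname{diag}(1,F)$ turns it into
$$\begin{pmatrix}\kappa D&Q\\Q&\kappa D\end{pmatrix},$$
which is unitarily equivalent to $(\kappa D+Q)\oplus(\kappa D-Q)$. ∎

Define $p_\pm=\chi_+(D\pm Q)$, using a faithful representation of $C^*\Gamma$. Let $\mathcal K$ denote the compact operators on $\mathcal E^N$.

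**Lemma 5.2.** *The projections $p_\pm$ lie in $B(\mathcal E^N)\otimes C^*\Gamma$, and $p_+-p_-\in\mathcal K\otimes C^*\Gamma$. Their difference class in $K_0(C^*\Gamma)$ is $\operatorname{sgn}(A)$.*

*Proof.* For an invertible self-adjoint operator $\mathcal T$ we have, as a strong principal value,
$$2\chi_+(\mathcal T)-1=\frac1\pi\int_{\mathbb R}(\mathcal T+iy)^{-1}\,dy.\tag{5.2}$$
If $Y\in B(\mathcal E^N)\otimes C^*\Gamma$ is self-adjoint, then the resolvents of $D+Y$ lie in $\mathcal K\otimes C^*\Gamma$, by the resolvent identity. Suppose that $D+Y$ and $D+Y'$ are invertible. By (5.2),
$$\chi_+(D+Y)-\chi_+(D+Y')=\frac1{2\pi}\int_{\mathbb R}(D+Y+iy)^{-1}(Y'-Y)(D+Y'+iy)^{-1}\,dy.$$
This integral converges in norm in $\mathcal K\otimes C^*\Gamma$. Taking $Y'=\Pi$ proves the first two assertions. The formula also shows that $\chi_+(D+Y)$ is norm continuous in $Y$ as long as $D+Y$ stays invertible.

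By Lemma 5.1 we may therefore replace $D\pm Q$ by $D\pm Q/\kappa$, or equivalently by $\kappa D\pm Q$, for any $\kappa\ge1$. Consider the paths
$$\kappa D\pm\big((1-t)Q+t\,\Pi Q\Pi\big),\qquad0\le t\le1.$$
Their $\Pi$-corner is the invertible matrix $\pm A$. The complementary corner has an inverse of norm $O(1/\kappa)$, and the off-diagonal blocks are bounded. By the Schur complement formula, the paths consist of invertible operators once $\kappa$ is large. At $t=1$ the positive spectral projections are $\chi_+(D)\otimes1+\Pi\otimes\chi_\pm(A)$. Their difference class is $\operatorname{sgn}(A)$. ∎

Regard $\mathcal E=(E\otimes E)_{\mathbb C}$ as a space of kernels on $Z\times Z$, and put
$$\eta(z,z')=\xi(z)+\xi(z').$$
Since $\xi$ has nonnegative coordinates, $\|\eta\|\ge\rho$ everywhere.

**Lemma 5.3.** *In every Clifford representation, $\|[p_\pm,c(\eta)]\|\le C$.*

*Proof.* Write $c(\eta)=c_1+c_2$, where $c_i$ is $c(\xi)$ acting on $V$ and on the $i$-th factor $E$.

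The operator $c(\xi)$ is self-adjoint. By Proposition 2.1(c) it therefore also preserves $\operatorname{dom}d^*$, and $\|[d^*,c(\xi)]\|\le C$. Up to grading signs, $D$ is a sum of four terms, namely $d$ and $d^*$ acting on either factor. Its domain is the intersection of their domains. Each $c_i$ commutes with the terms acting on the other factor. So $c(\eta)$ preserves $\operatorname{dom}D$, and $\|[D,c(\eta)]\|\le C$.

The operator $F$ commutes with $c(\eta)$, because $\eta$ is symmetric. Next,
$$\tau_g\otimes u_g=t_g\otimes t_{g^{-1}}^\top\otimes u_g,\qquad t_{g^{-1}}^\top\otimes u_g=(t_{g^{-1}}\otimes u_{g^{-1}})^*.$$
So Proposition 2.1(b) and (c) bound the commutators of $\tau_g\otimes u_g$ with $c_1$ and with $c_2$. Hence $\|[D\pm Q,c(\eta)]\|\le C$.

Finally, take the commutator with $c(\eta)$ in (5.2) for $\mathcal T=D\pm Q$. This gives
$$\|[p_\pm,c(\eta)]\|\le\tfrac12\,\|\mathcal T^{-1}\|\,\|[\mathcal T,c(\eta)]\|,$$
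which is at most $C$ by Lemma 5.1. ∎

## 6. Proof of Theorem B

Let $\mathcal A$ be the Higson–Kasparov–Trout algebra of $H$ [HKT]. It is the direct limit, over finite-dimensional subspaces $W\subset\mathbb R\Gamma$, of the algebras
$$C_0(\mathbb R)\,\hat\otimes\,C_0(W,\operatorname{Cliff}_{\mathbb C}W).$$
We forget its grading. We need the following features of the construction.

Constant vectors give self-adjoint multipliers $c(v)$, which are linear and equivariant in $v$ and satisfy $c(v)^2=\|v\|^2$. They extend by continuity to all $v\in H$. There is an invariant unbounded self-adjoint multiplier $B$, given at the stage $W$ by $x\hat\otimes1+1\hat\otimes w$. The formula
$$\beta_v(f)=f(B-c(v))$$
defines a homomorphism $\beta_v\colon C_0(\mathbb R)\to\mathcal A$. The element $\beta_v(f)$ is norm continuous in $v$, and $g\beta_v(f)=\beta_{gv}(f)$.

For $v\in W$ we have $(B-c(v))^2=x^2+\|w-v\|^2$ at the stage $W$. Consequently $\beta_v(f)$ is central when $f$ is even. If $f$ also vanishes outside $(-a,a)$, then
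$$\beta_v(f)\beta_{v'}(f)=0\quad\text{whenever }\|v-v'\|>2a.\tag{6.1}$$

We use two published theorems.

**(I) Bott periodicity** ([HKT], [HK]; see also [Ni, §7]). *For a countable group acting on $H$ by linear isometries, the equivariant homomorphism $\beta_0\colon C_0(\mathbb R)\to\mathcal A$ has a left inverse $\alpha$ in equivariant $E$-theory.* No properness of the action on $H$ is required.

**(II) Assembly for proper algebras** ([GHT], in particular Theorem 13.1). *The assembly map $K_*^\Gamma(\underline E\Gamma;\mathcal D)\to K_*(\mathcal D\rtimes\Gamma)$ is natural for equivariant $E$-theory morphisms and compatible with suspension. It is an isomorphism if $\mathcal D$ is proper.* Proper means that there is a nondegenerate equivariant homomorphism from $C_0(Y)$ to the central multipliers of $\mathcal D$, for some second countable locally compact proper $\Gamma$-space $Y$.

Take the data of Section 5, with $\rho$ to be chosen below.

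**Step 1: a proper ideal.** Let $\mathcal Z\subset\mathcal A$ be generated by the elements $\beta_v(f)$, where $v\in\Gamma\cdot\eta(Z\times Z)$ and $f\in C_0(-\rho/2,\rho/2)$ is even. This is an invariant central $C^*$-subalgebra.

Put $f_0(x)=\max(\rho/2-|x|,0)$. The spectrum $Y$ of $\mathcal Z$ is covered by the open sets $Y_v=\{\beta_v(f_0)\ne0\}$, and $gY_v=Y_{gv}$. For fixed $v,v'$ we have $\langle gv,v'\rangle\to0$ as $g\to\infty$. Since $\|v\|,\|v'\|\ge\rho$, it follows that $\|gv-v'\|>\rho$ for all but finitely many $g$. By (6.1), $gY_v\cap Y_{v'}$ is empty for these $g$. So $\Gamma$ acts properly on $Y$.

Thus $J=\overline{\mathcal Z\mathcal A}$ is a proper invariant ideal of $\mathcal A$. It contains $\beta_v(f)$ for every $v\in\eta(Z\times Z)$ and every $f\in C_0(-\rho/2,\rho/2)$, even or not.

**Step 2: moving the class into the ideal.** Represent $\mathcal B=\mathcal A\rtimes\Gamma$ faithfully and nondegenerately on a Hilbert space $V$. This is a Clifford representation, and $B$ commutes with the group action. Let $\mathcal J=J\rtimes\Gamma$, an ideal of $\mathcal B$.

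Fix $\varphi\in C_c^\infty(-\frac12,\frac12)$ such that $1+\varphi$ has modulus one and winding number one. On $\mathcal E\otimes V^N$ define unitaries
$$w_t=1+\varphi\Big(\frac{B-t\,c(\eta)}\rho\Big),\qquad0\le t\le1.$$
The operator $w_t-1$ is multiplication by the continuous $\mathcal A$-valued function $\beta_{t\eta}(\varphi(\cdot/\rho))$ on the compact space $Z\times Z$. So $w_t-1$ is a norm continuous path in $B(\mathcal E^N)\otimes\mathcal B$, and $w_1-1\in B(\mathcal E^N)\otimes\mathcal J$.

The projections $p_\pm$ commute with $B$. By Lemma 5.3 and Duhamel's formula,
$$\|[p_\pm,e^{iy(B-tc(\eta))}]\|\le C|y|.$$
Fourier inversion then gives $\|[p_\pm,w_t]\|\le C/\rho$. Since $C$ is independent of $\rho$, we can choose $\rho$ so that this is less than $\frac12$. Then the operators
$$v_t^\pm=1+p_\pm(w_t-1)p_\pm$$
are invertible.

By Lemma 5.2, $v_t^+-v_t^-$ lies in $\mathcal K\otimes\mathcal B$, and for $t=1$ it lies in $\mathcal K\otimes\mathcal J$. Therefore
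$$z_t=v_t^+(v_t^-)^{-1}$$
is a continuous path of invertible elements of $1+\mathcal K\otimes\mathcal B$. The class of $z_1$ comes from $K_1(\mathcal J)$.

At $t=0$, the element $z_0$ is the image under $\beta_0\rtimes\Gamma$ of the loop
$$x\mapsto\big(1+\varphi(x/\rho)p_+\big)\big(1+\varphi(x/\rho)p_-\big)^{-1}.$$
This loop represents the image of the difference class of $(p_+,p_-)$ under the Bott isomorphism
$$\operatorname{Bott}\colon K_0(C^*\Gamma)\to K_1(C_0(\mathbb R)\otimes C^*\Gamma).$$
By Lemma 5.2, $(\beta_0)_*\operatorname{Bott}(\operatorname{sgn}A)$ therefore comes from $K_1(J\rtimes\Gamma)$.

**Step 3: conclusion.** By (II), this class is in the image of assembly with coefficients in $\mathcal A$. Apply the left inverse $\alpha$ from (I). By naturality, $\operatorname{Bott}(\operatorname{sgn}A)$ is in the image of assembly with coefficients in $C_0(\mathbb R)$. Hence $\operatorname{sgn}(A)$ is in the image of $\mu$. ∎

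## 7. Proofs of Theorem A and Corollary C

The cellular chain complex of $\overline X$ is a finite free symmetric Poincaré complex over $\mathbb Q\Gamma$. Since $2$ is invertible, algebraic surgery below the middle dimension [Ra] represents its class by a matrix $A=A^*\in GL_N(\mathbb Q\Gamma)$.

By [LS, §§2–3], $\operatorname{sign}^{(2)}(\overline X)$ and $\operatorname{sign}(X)$ are obtained by applying the canonical trace and the augmentation to $\operatorname{sgn}(A)$. Likewise $\operatorname{sign}(X;V)$ is obtained by applying the trace of $V$. By Theorem B, $\operatorname{sgn}(A)$ is in the image of $\mu$.

*Proof of Theorem A.* For torsion-free $\Gamma$ the domain of $\mu$ is $K_0(B\Gamma)$. As in [LS], every element of its image is the higher index of an elliptic operator on a closed smooth manifold mapping to $B\Gamma$. The three traces give the $L^2$-index, the ordinary index, and the index twisted by the flat bundle $V$. The first two agree by Atiyah's theorem [At]. The third is $\dim V$ times the second by the Atiyah–Singer theorem, because the rational Chern character of a flat bundle is its rank. ∎

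*Proof of Corollary C.* For (1), apply Theorem A to the permutation representation of $\pi_1X$ on a fibre of $X'\to X$.

For (3), use Lück's theorem [Lü]: on the image of the assembly map, the canonical trace takes values in the stated ring.

For (2) we use the description of $\rho^{(2)}$ by Chang and Weinberger [CW]. Embed the fundamental group in a countable acyclic group $G$ by the construction of [BDH]. That construction uses only direct products, HNN extensions and increasing unions, so $G$ is torsion-free. The group $\Omega^{SO}_{4m-1}(BG)=\Omega^{SO}_{4m-1}$ is finite. So for some $k\ge1$ there are compact connected oriented manifolds $W,W'$ over $BG$ with $\partial W=kM$ and $\partial W'=kM'$.

The Atiyah–Patodi–Singer theorem and its $L^2$-version [LS, §3] give, up to a universal sign convention,
$$k\rho^{(2)}(M)=\operatorname{sign}^{(2)}(\overline W)-\operatorname{sign}(W),$$
and similarly for $M'$.

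Glue $W$ to $-W'$ along the mapping cylinders of $k$ copies of the homotopy equivalence. The result is a Poincaré space $X$ over $BG$. Both signatures satisfy Novikov additivity for this gluing. (The usual proof uses only Poincaré duality and exact sequences. For $L^2$-signatures it is carried out over the regular ring of affiliated operators.) Hence
$$k\big(\rho^{(2)}(M)-\rho^{(2)}(M')\big)=\operatorname{sign}^{(2)}(\overline X)-\operatorname{sign}(X),$$
which is zero by Theorem A. ∎
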